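\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\XXX}{\mathcal{X}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\odd}{{\rm odd}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\theoremstyle{definition}
\newtheorem*{guide}{Reader's guide}

\begin{document}

\title[Teichm\"uller curves in genus three]{Shadows of the Ceresa cycle and algebraically primitive Teichm\"uller curves in genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}

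\begin{abstract}
We prove that the $(2,3,4)$-triangle of Kenyon and Smillie generates the only algebraically primitive Teichm\"uller curve in genus three outside the hyperelliptic locus. Real multiplication attaches to a curve certain points of its Jacobian, the shadows of its Ceresa cycle. Over a Teichm\"uller curve these points are torsion. This yields new multiplicative relations at the cusps, which can be solved by hand.

As a consequence, every pseudo-Anosov Teichm\"uller disc in $\HHH(4)^{\odd}$ with cubic trace field is dense.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In genus two the primitive Teichm\"uller curves are all known, by work of Calta and McMullen (see \cite{Ca,Mc}). Genus three is the first in which a pseudo-Anosov diffeomorphism of a translation surface can have a cubic trace field. Hubert, Lanneau and M\"oller \cite{HLM} studied such surfaces in the hyperelliptic locus of $\HHH(2,2)^{\odd}$. They showed that those given by Thurston's construction have dense orbit, as soon as a non-parabolic completely periodic direction prevents the orbit from being closed.

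We are concerned here with the opposite question: which orbits with cubic trace field are closed? These are the \emph{algebraically primitive} Teichm\"uller curves in genus three. Three are known. The double heptagon and the regular $14$-gon \cite{Ve} are hyperelliptic. The unfolding of the triangle with angles $(2\pi/9,3\pi/9,4\pi/9)$, found by Kenyon and Smillie \cite{KS}, lies in $\HHH(3,1)$.

Finiteness was proved for $\HHH(3,1)$ by Bainbridge and M\"oller \cite{BM}, for $\HHH(4)$ by Matheus and Wright \cite{MW}, and for all of genus three by Bainbridge, Habegger and M\"oller \cite{BHM}; see \cite{EFW} for higher genus. These proofs do not give a list. The classification results I know of concern hyperelliptic components: Winsor \cite{Wi} treated $\HHH(2,2)^{\rm hyp}$, and Lee \cite{Le1,Le2} has recently studied these components in all genera. We have

\begin{Theorem}\label{main}
Let $(X,\omega)$ be a Veech surface of genus three with cubic trace field. If $X$ is not hyperelliptic, then $(X,\omega)$ lies in the $\GL_2^+(\R)$-orbit of the unfolding of the $(2,3,4)$-triangle.
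\end{Theorem}

In $\HHH(4)^{\odd}$ this gives a statement like that of \cite{HLM}, with no hypothesis on periodic directions.

\begin{Corollary}\label{dense}
Let $(X,\omega)\in\HHH(4)^{\odd}$ be stabilized by a pseudo-Anosov diffeomorphism with cubic trace field. Then
$\overline{\GL_2^+(\R)\cdot(X,\omega)}=\HHH(4)^{\odd}$.
\end{Corollary}

\begin{Remark}
We do not treat hyperelliptic surfaces, including those in the locus of \cite{HLM}. Nor do we treat quadratic trace fields.
\end{Remark}

\begin{guide}
The strategy is to list the possible cusps (Section~\ref{configs}) and to show that all but one are impossible.

Earlier work \cite{Mc,BM,BHM} uses two kinds of multiplicative relations at a cusp. They come from real multiplication and from the fact that differences of zeros are torsion. In Section~\ref{relations} we add a third kind. A self-adjoint endomorphism of the Jacobian defines a symmetric line bundle, whose restriction to the curve defines a point of the Jacobian. Such points are known as Chow--Heegner points \cite{DRS}, or as shadows of the Ceresa cycle \cite{ELS}. By a theorem of M\"oller they are torsion over a Teichm\"uller curve. We compute their limit by a variant of the classical contour integration for Riemann's constants. The answer, a $3\times3$ matrix which must be diagonal, is akin to the tropical Ceresa class \cite{Zh}.

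This relation excludes $\HHH(4)^{\odd}$ (Section~\ref{minimal}) and the cusps having a component with three nodes (Section~\ref{trivalent}), with one exception. In Section~\ref{KSsection} we show that the exception belongs to the Kenyon--Smillie curve. The remaining cusps are excluded in Section~\ref{fourvalent}, by expanding a relative period to first order.
\end{guide}

\section{Background}\label{background}

From now on $(X,\omega)$ is a non-hyperelliptic Veech surface of genus three with cubic trace field $K$. Since $\GL_2^+(\R)$ preserves hyperellipticity, no surface in its orbit is hyperelliptic.

\subsection{The family of curves}
Let $C$ be a finite unramified cover of the Teichm\"uller curve, chosen so that the universal curve extends to a stable family $f:\XXX\to\overline C$ in which the zeros of $\omega$ are sections. We use three results.

\begin{enumerate}
\item[(A)] \cite{Mo1} The field $K$ is totally real and acts, up to isogeny, by self-adjoint endomorphisms of the family of Jacobians. The Hodge bundle is a sum of eigenlines $L_1\oplus L_2\oplus L_3$, with $\omega=\omega_1\in L_1$. We write $\ell=\deg L_1>0$ and $\deg L_j=\lambda_j\ell$.
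\item[(B)] \cite{Mo2} The Mordell--Weil group of the family of Jacobians over $C$ is finite. In particular the difference of two zeros is torsion.
\item[(C)] \cite{CM} The sum $\lambda_2+\lambda_3$ equals $\frac35$, $\frac34$, $\frac23$, $\frac56$ in $\HHH(4)^{\odd}$, $\HHH(3,1)$, $\HHH(2,2)^{\odd}$, $\HHH(2,1,1)$ respectively.
\end{enumerate}

The zero sections $S_i$, of orders $k_i$, are disjoint, and $\omega_{\XXX/\overline C}=f^*L_1(\sum k_iS_i)$. By adjunction,
\begin{equation}\label{selfint}
\deg S_i^*\omega_{\XXX/\overline C}=-S_i^2=\ell/(k_i+1).
\end{equation}
The next lemma is well known (compare \cite{BHM}).

\begin{Lemma}\label{known}
\begin{enumerate}
\item Any two zeros lie on different components of some singular fibre.
\item In $\HHH(4)^{\odd}$, $\HHH(3,1)$ and $\HHH(2,1,1)$, one of the other two eigenforms, which we call $\omega_2$, vanishes at the multiple zero of $\omega$ on every fibre.
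\end{enumerate}
\end{Lemma}

\begin{proof}
If $S$ and $S'$ are never separated, the torsion divisor $S-S'$ has degree zero on every component of every fibre. Then $(S-S')^2=0$, contrary to \eqref{selfint}. If $L_j$ does not vanish along a zero of order $k$, then $\lambda_j\le 1/(k+1)$ by \eqref{selfint}. By (C) this cannot hold for both $j=2$ and $j=3$.
\end{proof}

\subsection{Cusps}
A cusp of $C$ corresponds to a completely periodic direction \cite{Ve}. The stable fibre has rational components and one node for each cylinder, and $\omega$ has a simple pole at every node. Let $\Gamma$ be the dual graph. On each component we choose a coordinate $x$ in which a zero of highest order is at $\infty$. A half-edge $h$ of $\Gamma$ corresponds to a point $x_h$, and $\bar h$ denotes the opposite half-edge.

Let $r_h$ be the residue of $\omega$ at $x_h$. On each component,
\begin{equation}\label{residue}
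r_h=\text{const}\cdot\prod_s(x_h-s)\Big/\prod_{h'\ne h}(x_h-x_{h'}),
\end{equation}
where $s$ runs over the finite zeros. Let $\zeta_h=(x-x_h)(1+\cdots)$ be the local coordinate with $\omega=r_h\,d\zeta_h/\zeta_h$. For a suitable parameter $t$ at the cusp, the fibre $X_t$ is obtained by plumbing each edge $e=\{h,\bar h\}$:
\[
\zeta_h\zeta_{\bar h}=q_e=c_et^{m_e}.
\]
The positive integers $m_e=m_h$ are proportional to the moduli of the cylinders.

Suppose an involution of the stable fibre negates $\omega$ and exchanges the two branches of every node. Then it extends to $X_t$ and acts by $-1$ on the vanishing cycles, hence on homology, so $X_t$ is hyperelliptic. We will say that such a cusp is \emph{symmetric}. By assumption there is no symmetric cusp.

Let $\delta_h=(r_h^{(1)},r_h^{(2)},r_h^{(3)})$ be the vector of residues of $\omega_1,\omega_2,\omega_3$ at $x_h$. It satisfies $\delta_{\bar h}=-\delta_h$, and the $\delta_h$ at each vertex sum to zero. These are the only rational relations. The monodromy commutes with $K$, so we may scale the eigenforms to make the residues real and
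\begin{equation}\label{frame}
\sum_e m_e\,\delta_e\otimes\delta_e=\mathrm{Id}.
\end{equation}
Here $u\otimes w$ is the operator $\xi\mapsto\la w,\xi\ra u$ on Euclidean $\R^3$, whose standard basis is $e_1,e_2,e_3$. We write $\delta_e=\delta_h$ once an orientation of $e$ is chosen.

Let $H$ be the $\Q$-span of the $\delta_h$. It is a line over $K$, which acts by diagonal matrices, and the scalar product is rational on $H$. We will use the following facts without comment. If $\delta_h$ and $\delta_{h'}$ are not proportional, then $r_h/r_{h'}$ is a cubic irrationality, with conjugates $r_h^{(j)}/r_{h'}^{(j)}$. A non-zero element of $K$ is invertible, and a non-scalar one preserves no line or plane of $H$.

In the situation of Lemma~\ref{known}(2), on the component of the multiple zero,
\begin{equation}\label{HN}
\sum_h x_h\delta_h\in\C e_3,\qquad\text{where}\qquad e_3=\sum_e m_er_e^{(3)}\delta_e .
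\end{equation}

\section{Configurations}\label{configs}

\begin{Proposition}\label{list}
If $\Gamma$ has more than one vertex, it is of one of the following types.
\begin{enumerate}
\item[(a)] Two vertices joined by three edges, with a loop at one of them.
\item[(b)] A $4$-valent vertex joined by double edges to two trivalent vertices, which are joined by one edge.
\item[(c)] The complete graph on four vertices.
\item[(d)] A graph containing two trivalent vertices joined by a double edge.
\item[(e)] Two vertices joined by four edges.
\item[(f)] Two vertices joined by two edges, with a loop at each.
\end{enumerate}
\end{Proposition}

\begin{proof}
The valence of a vertex exceeds by $2$ the total order of the zeros on its component. So the valences are $(5,3)$, $(4,4)$, $(4,3,3)$ or $(3,3,3,3)$. No edge separates, since all residues are non-zero. In particular a trivalent vertex has no loop. The four cases give respectively (a); (e) or (f); (b) or (d); (c) or (d).
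\end{proof}

\section{Multiplicative relations at a cusp}\label{relations}

Let $v:\C^*\to\R$ be a group homomorphism. Examples are $\log|\sigma(\cdot)|$ for an automorphism $\sigma$ of $\C$, and extensions of $p$-adic valuations. We call $v$ \emph{rational} if its values lie in $\Q$. On a finitely generated group, every $v$ is a real combination of rational ones. A number killed by all $v$ is a root of unity. Put
\[
\rho_h=v(r_h),\qquad Y_h=\sum_{h'\neq h}v(x_h-x_{h'})\,\delta_{h'},
\]
where $h'$ runs over the other half-edges at the same vertex.

\begin{Theorem}\label{rel}
For every $v$ the following hold.
\begin{enumerate}
\item[(i)] If $s$ is a finite zero of $\omega$ on a component, then $\sum_h v(s-x_h)\delta_h=0$ on that component.
\item[(ii)] There is a diagonal matrix $b=b(v)$ such that, for every edge $e=\{h,\bar h\}$,
\[
Y_h-Y_{\bar h}+v(c_e)\,\delta_h=m_e\,b\,\delta_h .
\]
\item[(iii)] The following matrix, which has trace zero, is diagonal:
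\[
T=T(v)=\sum_e m_e\,\big(\delta_e\times(Y_h+Y_{\bar h})\big)\otimes\delta_e .
\]
\end{enumerate}
Both $b$ and $T$ are linear in $v$. If $v$ is rational, then $b\in K$ and $T$ is a fixed real multiple of an element of $K$. In particular $T$ is then zero or invertible.
\end{Theorem}

Parts (i) and (ii) restate the torsion and cross-ratio equations of \cite{BM,BHM}. Part (iii) is the new relation.

\subsection{Proof of (i) and (ii)}
For $\eta\in H$, let $\omega_\eta=\sum\eta_j\omega_j$ be the form on $X_t$ with period $2\pi i\la\eta,\delta_h\ra$ around $x_h$. Let $p$ be a path between zeros. By (B), it has the same periods as a rational cycle. Choose a $K$-line in $H_1(X_t,\Q)$ complementary to the vanishing cycles. As the $\omega_j$ are eigenforms, there are a diagonal matrix $z=z(t)$ and vectors $n_p\in H$ such that
\begin{equation}\label{period}
\int_p\omega_\eta\in\la\eta,z\,n_p\ra+2\pi i\Q\qquad(\eta\in H).
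\end{equation}
By \eqref{frame} and the Picard--Lefschetz formula, we can normalize so that $z=\log t\cdot\mathrm{Id}+z_0+o(1)$.

For a path inside one component the integral stays bounded as $t\to0$. So $n_p=0$ and the integral is constant in $t$. Exponentiating its limit gives (i).

On the part of $X_t$ coming from one component, put $U^\eta=\exp\int_\infty^x\omega_\eta$. It tends to $\prod(x-x_h)^{\la\eta,\delta_h\ra}$. Let $p$ join the two base zeros through $h$ and $\bar h$. Then $\exp\int_p\omega_\eta$ is the ratio of the two functions $U^\eta$ on the neck. It is therefore asymptotic to
\[
q_e^{\la\eta,\delta_h\ra}\prod_{h'\ne h}(x_h-x_{h'})^{\la\eta,\delta_{h'}\ra}\prod_{h'\ne \bar h}(x_{\bar h}-x_{h'})^{-\la\eta,\delta_{h'}\ra}.
\]
Comparing powers of $t$ with \eqref{period} shows that $n_p=n_h:=m_e\delta_h$. Comparing leading coefficients gives (ii), with $b$ defined by $\la\eta,bn\ra=v(\exp\la\eta,z_0n\ra)$. This bilinear form is $K$-balanced, so $b$ is diagonal. \qed

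\subsection{Proof of (iii)}
Write $Q(\eta,n)=\exp\la\eta,zn\ra$. Choose a lattice $N\subset H$ containing all the $n_h/2$. Choose a lattice $\Lambda\subset H$ so small that \eqref{period} holds modulo $2\pi i\Z$ for $\eta\in\Lambda$. The functions $U^\eta$ then define the Abel--Jacobi map from $X_t$ to $J'={\rm Hom}(\Lambda,\C^*)/N$. Here $n$ acts by multiplication by $Q_n=Q(\cdot,n)$, and $J'$ is isogenous to the Jacobian.

Let $a\in K$ be totally positive and sufficiently divisible. The functions $\vartheta$ satisfying
\[
\vartheta(Q_nU)=Q(an,n)^{-1/2}\,U^{-an}\,\vartheta(U)\qquad(n\in N)
\]
are the sections of a very ample symmetric line bundle on $J'$. Pulled back to the Jacobian, it agrees up to powers with the pull-back of the Poincar\'e bundle by $(1,a)$. The latter bundle is defined over all of $C$. So the zero divisor $D$ of $\vartheta$ on $X_t$, minus a multiple of a zero of $\omega$, defines up to torsion a rational multiple of a section of the family of Jacobians. This is the \emph{shadow} of $a$. By (B) it is torsion. Hence there is $n\in H$ such that, up to roots of unity,
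\begin{equation}\label{shadow}
\prod_{x\in D}U^\gamma(x)=Q(\gamma,n)\qquad(\gamma\in\Lambda).
\end{equation}

For functions without zeros near a loop $\alpha$ based at $x_0$, consider the symbol
\[
(F,G)_\alpha=\exp\frac1{2\pi i}\Big(\int_\alpha\log F\,d\log G-\log G(x_0)\int_\alpha d\log F\Big).
\]
It is bimultiplicative, and $(c\zeta^k,c'\zeta^l)_\alpha=\pm c^l/c'^k$ on a circle around $\zeta=0$. If $G$ has no zero on a planar domain, the product of the symbols over the boundary is $\prod_{F(x)=0}G(x)^{-1}$.

Cut $X_t$ along the middle circles $\alpha_e$ of the necks, and apply this to $F=\vartheta(U)$ and $G=U^\gamma$ on each piece. On the neck $e$, the functions $U$ from the two sides are $Q_{n_h/2}V$ and $Q_{-n_h/2}V$, where $V$ is their geometric mean. The two values of $\vartheta$ have ratio $V^{-an_h}$. So the two sides of $\alpha_e$ together contribute $(V^{an_h},V^\gamma)_{\alpha_e}^{\pm1}$, with a sign independent of $e$. There is an additional factor $Q(\gamma,n')$, with $n'\in H$ independent of $\gamma$. Thus \eqref{shadow} becomes, with a new $n$ and up to roots of unity,
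\begin{equation}\label{symbols}
\prod_e\,(V^{an_h},V^\gamma)_{\alpha_e}=Q(\gamma,n).
\end{equation}
By continuity, $n$ does not depend on $t$.

On $\alpha_e$ every $V^\eta$ is asymptotic to a monomial in $\zeta_h$ of degree $\la\eta,\delta_h\ra$. So the $e$-th symbol is asymptotic to $\pm V^{\eta_e}$, where
\[
\eta_e=m_e\big(\la\gamma,\delta_e\ra\, a\delta_e-\la a\delta_e,\delta_e\ra\,\gamma\big).
\]
As $\la\eta_e,\delta_e\ra=0$, the function $V^{\eta_e}$ tends to a non-zero constant, on which $v$ takes the value $\frac12\la\eta_e,Y_h+Y_{\bar h}\ra$. The left side of \eqref{symbols} thus has a finite non-zero limit, and so $n=0$. Applying $v$ to the limit, for all $\gamma$, gives
\[
\sum_e m_e\; a\delta_e\times\big(\delta_e\times(Y_h+Y_{\bar h})\big)=0 .
\]
By linearity this holds for every diagonal $a$. For $a=e_j\otimes e_j$ it says that $e_j\times Te_j=0$, which is (iii).

Finally, cross products of vectors of $H$ lie in a fixed real multiple of $H$, and a diagonal matrix preserving $H$ belongs to $K$. This gives the last assertions of the theorem. \qed

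\medskip
We record one more fact. Let $\varepsilon$ be a unit vector. If $\la a\varepsilon,\varepsilon\ra=0$ for every traceless diagonal $a$, then the coordinates of $\varepsilon$ are $\pm1/\sqrt3$. Two such vectors are never orthogonal. Therefore:
\begin{equation}\label{nozero}
\text{in no orthonormal basis do all traceless elements of $K$ have zero diagonal.}
\end{equation}

\section{The minimal stratum}\label{minimal}

\begin{Theorem}\label{H4}
The surface $(X,\omega)$ does not belong to $\HHH(4)^{\odd}$.
\end{Theorem}

Assume that it does. At any cusp, $\Gamma$ consists of three loops $e\in\Z/3$. Let the branches of the node $e$ be $a_e\pm d_e$, with residues $\pm r_e$. Put $s_e^{(j)}=m_er_e^{(j)}$. By \eqref{HN} we may assume that $d_e=s_e^{(3)}$. Throughout this section, $\{e,f,g\}=\{1,2,3\}$.

\subsection{The stable form}
Put $p_e=r_ed_e$. The zero of order four at $\infty$ gives
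\[
\sum p_e=\sum p_ea_e=\sum p_e(3a_e^2+d_e^2)=\sum p_e(a_e^3+a_ed_e^2)=0.
\]
By the first two equations we may translate $x$ so that $a_e=-\frac\kappa3(p_{e+1}-p_{e+2})$. Then $a_{e+1}-a_{e+2}=\kappa p_e$. The cusp is not symmetric, so $\kappa\neq0$.

Since $\sum p_e(p_{e+1}-p_{e+2})^3=0$, the fourth equation says that $\sum p_e(p_{e+1}-p_{e+2})d_e^2=0$. Equivalently, $d_e^2$ is an affine function of $p_e^2$. By the third equation its slope is $\kappa^2$. So, with $u_e=\kappa r_e$, the number $d_e^2(u_e^2-1)$ is independent of $e$. It is non-zero because $r_e\neq\pm r_f$. Note that $u_e^2$ lies in the normal closure of $K$.

After rescaling $x$ we can therefore write
\begin{equation}\label{zparam}
d_e=z_e-z_e^{-1},\qquad u_ed_e=z_e+z_e^{-1},\qquad z_e^2=\frac{u_e+1}{u_e-1},\qquad\sum_e(z_e+z_e^{-1})=0 .
\end{equation}
Put $U_f(x)=(x-a_f-d_f)/(x-a_f+d_f)$. Substituting \eqref{zparam}, we find, for $f=e\pm1$,
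\[
U_f(a_e+d_e)\,U_f(a_e-d_e)=z_f^{\pm2},\qquad R_g:=\frac{U_f(a_e+d_e)}{U_f(a_e-d_e)}=\Big(\frac{z_ez_f+1}{z_e+z_f}\Big)^2 .
\]

\begin{Lemma}\label{dep}
Suppose that the numbers $k_e=v(z_e)$ are not all zero. Then none of them is zero. Moreover:
\begin{enumerate}
\item for all $i,j$, the vectors $(k_e^2)$, $\big((s_e^{(j)})^2\big)$ and $(k_e/r_e^{(i)})$ are linearly dependent;
\item if $k_1v(R_1)=k_2v(R_2)$, then $k_3v(R_3)$ has the same value.
\end{enumerate}
\end{Lemma}

\begin{proof}
The vectors $\sqrt{m_e}\,\delta_e$ form an orthonormal basis. In this basis $T$ is $\pm2$ times the symmetric matrix $G$ with zero diagonal and $G_{ef}=k_g/\sqrt{m_g}$. By \eqref{nozero}, the matrices $T(v)$ lie on one line. So $G$ is a real multiple of a non-scalar element of $K$. Its eigenvalues $\mu_j$ are thus distinct and non-zero, and all $k_e\neq0$.

The eigenvectors $(\sqrt{m_e}\,r_e^{(j)})_e$ have no zero entry. Put $\nu_e=G_{ef}G_{eg}/G_{fg}$. These numbers are distinct, since otherwise there would be an eigenvector with a zero entry. Solving the eigenvector equations gives, with factors independent of $e$,
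\[
r_e^{(j)}\propto\frac1{k_e(\mu_j+\nu_e)},\qquad s_e^{(j)}\propto k_ew_e,\qquad\text{where}\quad w_e=\frac{\nu_e}{\mu_j+\nu_e},\quad\sum_e w_e=1 .
\]
As $\sum w_e=1$, the $w_e$ are the roots of a cubic of the form $(1-w)(w^2+A)=B$. So $w_e^2$ is an affine function of $1/(1-w_e)=1+\nu_e/\mu_j$. Multiplying by $k_e^2$ gives (1).

By Theorem~\ref{rel}(ii), $v(R_g)=\sum_jb_{jj}s_e^{(j)}s_f^{(j)}$. Now $s_e^{(j)}s_f^{(j)}$ is proportional to $1/s_g^{(j)}$, hence to $(1+\mu_j/\nu_g)/k_g$. So $k_gv(R_g)$ is an affine function of $1/\nu_g$. This gives (2).
\end{proof}

\subsection{Proof of Theorem~\ref{H4}}

\begin{Claim}
All conjugates of $z_e$ have modulus one.
\end{Claim}

\begin{proof}[Proof of the Claim]
Let $v=\log|\sigma(\cdot)|$. The three numbers $\sigma(u_e)$ are either all real or all imaginary. If they are imaginary, then $|\sigma(z_e)|=1$.

Suppose they are real. Then the $k_e^2$ are distinct and non-zero, and the sign of $\sigma(u_e)^2-1$ does not depend on $e$. So either $\sigma(u_e)=\coth k_e$ for all $e$, or $\sigma(u_e)=\tanh k_e$ for all $e$. Accordingly $\sigma(d_e)^2$ is proportional to $\sinh^2k_e$ or to $\cosh^2k_e$. By Lemma~\ref{dep}(1), a non-trivial function of one of the forms
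\[
\alpha+\beta\,\frac{\sinh^2k}{k^2}+\gamma\,\frac{\tanh k}{k},\qquad \alpha+\beta\,\frac{\cosh^2k}{k^2}+\gamma\,\frac{\coth k}{k}
\]
has three positive zeros in the variable $y=k^2$.

The four non-constant functions here are strictly convex in $y$, as their power series or partial fraction expansions show. This excludes $\beta\gamma\ge0$. Suppose $\beta\gamma<0$. The first function is then strictly monotone. The second one, multiplied by $y$, is strictly convex or concave, because $\cosh^2k$ is convex in $y$ and $k\coth k$ is concave. In no case are there three zeros.
\end{proof}

\begin{Claim}
The $z_e$ are units.
\end{Claim}

\begin{proof}[Proof of the Claim]
Let $v$ be a $p$-adic valuation with $(k_e)\ne0$. Reversing an edge inverts $z_e$, so we may assume $k_1\ge k_2\ge k_3>0$. The last equation of \eqref{zparam} forces $k_1=k_2$.

Suppose $k_3<k_1$. The same equation gives $v(z_1+z_2)=2k_1-k_3$. Hence $v(R_1)=v(R_2)=-2k_3$ and $v(R_3)=-2(2k_1-k_3)$. This contradicts Lemma~\ref{dep}(2).

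So $k_1=k_2=k_3$. Put $\tau_e=1/u_e$. By Lemma~\ref{dep}(1), the $\tau_e$ are the three roots of a cubic $(\alpha+\beta\tau)(1-\tau^2)+\gamma$. Hence $\sum_{e<f}\tau_e\tau_f=-1$. This means that $\prod(1+\tau_e)=-\prod(1-\tau_e)$, that is, $(z_1z_2z_3)^2=-1$. But $\sum k_e>0$.
\end{proof}

By Kronecker's theorem the $z_e$ are roots of unity. So \eqref{zparam} is a vanishing sum of six roots of unity.

A vanishing subsum with two terms would give $u_e=0$ or $u_e=\pm u_f$. In a vanishing subsum with three terms, the square of each term is the product of the other two. If it contains $z_e$ and $z_e^{-1}$, then some $d_f=0$. Otherwise it is $\sum z_e^{\pm1}$, and subtracting its complex conjugate gives $\sum\pm d_e=0$. This is impossible, as the $d_e$ are independent over $\Q$.

So the sum is minimal. By Mann's theorem \cite{Ma}, the ratios of its terms are then $30$-th roots of unity. Thus $u_1/u_2$ lies in a field of degree $8$, although it is cubic. The theorem is proved. \qed

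\section{Cusps with a trivalent vertex: reduction steps}\label{trivalent}

Let $1,2,3$ be the half-edges at a trivalent vertex, and let $\Pi$ be the plane spanned by $\delta_1,\delta_2,\delta_3$. By \eqref{residue}, $x_2-x_3$ is proportional to $r_1$, and so on cyclically. Hence
\begin{equation}\label{Ytri}
Y_1\equiv(\rho_3-\rho_2)\,\delta_2\pmod{\delta_1}.
\end{equation}

\begin{Lemma}\label{typed}
There is no cusp of type {\rm(d)}.
\end{Lemma}

\begin{proof}
Let $1,2$ be the double edge, and let $v$ be rational. The residues at the two vertices are opposite. So Theorem~\ref{rel}(ii) gives $b\Pi\subset\Pi$, and $b$ is scalar. It then gives $2(\rho_3-\rho_2)=0$. As this holds for all $v$, we get $r_2=\pm r_3$, which is false.
\end{proof}

\begin{Lemma}\label{equal}
At a cusp of type {\rm(a)}, {\rm(b)} or {\rm(c)}, the matrices $b(v)$, for rational $v$, represent every class in $K/\Q$. The three edges at any trivalent vertex have the same modulus.
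\end{Lemma}

\begin{proof}
First, $r_1/r_3$ and $r_2/r_3$ are multiplicatively independent. Otherwise, after renumbering, the three conjugates of $-r_1/r_3$ would solve $|x|^k|1-x|^l=1$ for some $k\ge0$ and $l>0$. This equation has at most two non-zero real solutions.

The edges not at our vertex form a cycle. Let $\gamma\in H$ be the corresponding vector: $\la\delta_h,\gamma\ra=\pm1$ on the cycle, and $\gamma\perp\Pi$.

Suppose $b(v)$ is scalar. Then $\delta_h\times Y_h=\delta_h\times Y_{\bar h}$ for every $h$. By \eqref{Ytri}, the edges $1,2,3$ contribute to $T$ a non-zero constant times $\gamma\otimes\sum m_hD_h\delta_h$, where $D_h=\rho_{h+2}-\rho_{h+1}$. For the edges of the cycle, the vectors $\delta_h\times Y_h$ lie on one line, which is different from $\R\gamma$. Indeed:
\begin{itemize}
\item in type (a) there is only one such vector, and it is orthogonal to $\gamma$;
\item in type (b) they are normal to the plane of the other trivalent vertex;
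\item in type (c) each is normal to two distinct planes, and so vanishes.
\end{itemize}
Thus $T$ is singular, hence zero, and $\sum m_hD_h\delta_h=0$. So $m_hD_h$ is independent of $h$. As $\sum D_h=0$, we get $\rho_1=\rho_2=\rho_3$. With the multiplicative independence, this proves the first assertion.

At a vertex of the cycle, let $h^\pm$ be the half-edges with $\la\delta_{h^\pm},\gamma\ra=\pm1$. By \eqref{residue} and Theorem~\ref{rel}(i), the sum of $\la Y_h,\gamma\ra$ over the other half-edges at this vertex is $\rho_{h^-}-\rho_{h^+}$. Summing along the cycle gives $\sum_{h=1}^3\la Y_{\bar h},\gamma\ra=0$. By Theorem~\ref{rel}(ii), $\la b\sum m_h\delta_h,\gamma\ra=0$ for all $b\in K$. Hence $\sum m_h\delta_h=0$, that is, $m_1=m_2=m_3$.
\end{proof}

In types (b) and (c), all moduli are therefore equal to some $m$. In the next two proofs we put $B=mb$. We use new orthogonal coordinates, in which the $\delta_h$ are proportional to integer vectors. The elements of $K$ are then rational symmetric matrices.

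\begin{Lemma}\label{typeb}
There is no cusp of type {\rm(b)}.
\end{Lemma}

\begin{proof}
Let $1,2,3,4$ be the half-edges at the $4$-valent vertex. Let the trivalent vertices carry $\bar1,\bar2,5$ and $\bar3,\bar4,\bar5$. We may take
\[
\delta_1,\delta_2=(\pm2,0,1),\qquad\delta_3,\delta_4=(0,\pm2,-1),\qquad\delta_5=(0,0,2).
\]
By \eqref{Ytri}, each modulo its own $\delta_h$,
\begin{align*}
Y_{\bar1}&\equiv(\rho_2-\rho_5)\delta_2,&Y_{\bar2}&\equiv(\rho_1-\rho_5)\delta_1,&Y_5&\equiv(\rho_1-\rho_2)\delta_1,\\
Y_{\bar3}&\equiv(\rho_4-\rho_5)\delta_4,&Y_{\bar4}&\equiv(\rho_3-\rho_5)\delta_3,&Y_{\bar5}&\equiv(\rho_3-\rho_4)\delta_3 .
\end{align*}
For the edge $5$, Theorem~\ref{rel}(ii) gives $\rho_1-\rho_2=B_{13}$ and $\rho_3-\rho_4=-B_{23}$. For the other edges it gives $Y_e+Y_{\bar e}\equiv B\delta_e+2Y_{\bar e}$. Substituting, we find that $T$ is a non-zero constant times
\[
T'=\begin{pmatrix}-B_{12}&\kappa&B_{23}\\ \kappa&-B_{12}&B_{13}\\ B_{23}&B_{13}&2B_{12}\end{pmatrix},
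\]
for some $\kappa$.

By Lemma~\ref{equal} we can choose $v$ so that $B$ is non-scalar and $B_{12}=0$. Subtracting a scalar, assume $B_{33}=0$. As $B$ has no rational eigenvector, $B_{13}B_{23}\ne0$. Now $T'$ commutes with $B$, and the entries $(1,3)$ and $(2,3)$ of the commutator give $B_{11}=\kappa=B_{22}$. But then $(B_{23},-B_{13},0)$ is a rational eigenvector of $B$.
\end{proof}

\begin{Lemma}\label{typec}
There is no cusp of type {\rm(c)}.
\end{Lemma}

\begin{proof}
We may take the residues at one vertex to be $\delta=(1,-1,0)$ and its cyclic permutations. Those at the other vertices are obtained by changing two signs.

For the edge with $\delta_h=\delta$, the vectors $\delta\times Y_h$ and $\delta\times Y_{\bar h}$ are multiples of $(1,1,1)$ and $(1,1,-1)$. Their difference is
\[
\delta\times B\delta=(B_{23}-B_{13})(1,1,0)+(B_{11}-B_{22})(0,0,1).
\]
So their sum is $(B_{11}-B_{22})(1,1,0)+(B_{23}-B_{13})(0,0,1)$. Take $B$ traceless and add up over the six edges. We find that $T$ is a non-zero constant times $6B^{\rm diag}-2B^{\rm off}$, in terms of the diagonal and off-diagonal parts of $B$.

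Hence $B^{\rm diag}\in K$. It has rational eigenvalues and trace zero, so it vanishes. By Lemma~\ref{equal} this holds for every traceless $B\in K$, contrary to \eqref{nozero}.
\end{proof}

\begin{Lemma}\label{typea}
A cusp of type {\rm(a)} can occur only in $\HHH(3,1)$.
\end{Lemma}

\begin{proof}
Let $x_1,x_2,x_3$ be the points where the $5$-valent component meets the other one. By Theorem~\ref{rel}(i), every finite zero on this component is equidistant from these three points. In $\HHH(1,1,1,1)$ there would be two such zeros, which is impossible. In $\HHH(2,1,1)$ there would be one. But there \eqref{HN} shows that $x_e$ is an affine function of the real number $m_er_e^{(3)}$, so the three points are collinear.
\end{proof}

\section{The Kenyon--Smillie curve}\label{KSsection}

\begin{Theorem}\label{H31}
There is at most one algebraically primitive Teichm\"uller curve in $\HHH(3,1)$.
\end{Theorem}

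The reducible cusps in this stratum are of type (a), and they exist by Lemma~\ref{known}. We first determine them, and then recover the curve.

\subsection{The reducible cusps}
On the $5$-valent component put the branches of the loop at $\pm1$, with residue vectors $\pm\delta_*$ and modulus $m_*$. Let $x_e$, for $e\in\Z/3$, be the other three nodes. By Lemma~\ref{equal} they have a common modulus $m$. By \eqref{frame}, the $\delta_e$ form an equilateral triangle in the plane $\Pi=\delta_*^\perp$.

\begin{Proposition}\label{cusp}
We have $m_*=m$. The set $\{x_e\}$ is uniquely determined up to sign, and $\sum x_e\ne0$.
\end{Proposition}

\begin{proof}
Put
\[
u_e=v\Big(\frac{x_e-1}{x_e+1}\Big),\qquad w_e=v(x_e^2-1),\qquad l_e=v(x_{e+1}-x_{e+2}).
\]
By \eqref{residue}, $w_e=l_e-\rho_e$ up to a constant, and $\sum u_e=0$ because the residues at $\pm1$ are opposite. Theorem~\ref{rel}(ii) reads
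\begin{equation}\label{Ia}
(l_{e+2}+\rho_{e+2}-l_{e+1}-\rho_{e+1})\,\delta_{e+1}+u_e\delta_*\equiv m\,b\,\delta_e\pmod{\delta_e}.
\end{equation}
Call the $\Pi$-block of an operator its restriction to $\Pi$ followed by the projection to $\Pi$. By definition of $T$,
\begin{equation}\label{IIa}
T\delta_*=\delta_*\times\sum w_e\delta_e,\qquad \text{$\Pi$-block of $T$}=m\sum u_e\,(\delta_e\times\delta_*)\otimes\delta_e .
\end{equation}

Let $v$ be rational. If $T=0$, then $u=0$, so $b\Pi\subset\Pi$ and $b$ is scalar. By Lemma~\ref{equal}, the $T(v)$ therefore span all traceless diagonal matrices. Since $\la T\delta_*,\delta_*\ra=0$, we may choose the signs of the eigenforms so that $\delta_*=r_*(1,1,1)$.

The cyclic permutation of the coordinates now permutes the $\delta_e$. In particular $K$ is a cyclic field. We can number the edges so that, for some real $\kappa$ and $\phi$,
\[
r_e^{(3)}=r_*\kappa\cos\psi_e,\qquad r_e=r_*\kappa\cos\psi_{e+1},\qquad\psi_e=\phi+2\pi e/3 .
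\]
By \eqref{HN}, $x_e=\beta+R\cos\psi_e$ with $R=2\kappa m/m_*$. The triple zero at $\infty$ gives
\[
\sum r_ex_e=\sum r_ex_e^3=-2r_*,\qquad\sum r_ex_e^2=0 .
\]
With $\chi=3\phi-\pi/3$, these equations become
\begin{equation}\label{alg}
\kappa R=\tfrac83,\qquad\beta=-\tfrac12R\cos\chi,\qquad3R^2\sin^2\chi=4,\qquad\text{whence}\quad m_*=4m\sin^2\chi .
\end{equation}
It remains to find $\phi$.

Let $\varpi=e^{2\pi i/3}$. Identify $\Pi$ isometrically with $\C$ so that $\delta_e=|\delta_0|\varpi^e$. For a triple $(f_e)$ write $\hat f=\sum f_e\varpi^e$. Let $n$ be the unit vector along $\delta_*$, and orient $\R^3$ so that $n\times\xi=i\xi$ on $\Pi$.

The projection of $e_3$ to $\Pi$ is a real multiple of $e^{-i\phi}$. It follows that a traceless diagonal matrix $a$ has $an\in\Pi$ and $\Pi$-block
\[
\xi\mapsto c\,e^{-3i\phi}\,\overline{an}\;\bar\xi,\qquad\text{where } c=\pm1/\sqrt2 \text{ does not depend on } a.
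\]
Apply this to the traceless part of $b$ in \eqref{Ia}, and to $T$ in \eqref{IIa}. With $\mu=cm|\delta_0||\delta_*|$, we obtain respectively
\[
\hat l+\hat\rho=\mu e^{3i\phi}\hat u,\qquad\hat l-\hat\rho=\mu e^{-3i\phi}\hat u .
\]
Put $C_e=v(\cos\psi_e)$ and $S_e=v(\sin\psi_e)$. Then $\hat l=\hat S$ and $\hat\rho=\bar\varpi\hat C$. The residues are non-zero and the $x_e$ are distinct, so $\tan3\phi\ne0,\infty$. Hence, for every $v$,
\begin{equation}\label{star}
\hat C=i\varpi\tan(3\phi)\,\hat S .
\end{equation}

Let $v$ be $p$-adic, and suppose $\hat C\neq0$. The cosines sum to zero, so we may assume $C_0>C_1=C_2$. The sines are proportional to the differences of the cosines, so $S_1=S_2$. Then $\hat C$ and $\hat S$ are both real, contrary to \eqref{star}. Therefore the ratios of the cosines are units, and so are the ratios of their differences.

Consider the number
\[
\prod_e\frac{\cos\psi_{e+1}-\cos\psi_{e+2}}{\cos\psi_e}=\pm3\sqrt3\tan3\phi .
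\]
It is Galois invariant and an algebraic integer. So is $27$ divided by it, because $3\cos\psi_e$ is a difference of two of the numerators. Hence $|\tan3\phi|$ is $3^{\pm1/2}$ or $3^{\pm3/2}$.

Now take $v=\log|\cdot|$. The ratio $F=\hat C/\hat S$ depends only on $\tan3\phi$, and we evaluate it in these eight cases.
\begin{itemize}
\item If $|\tan3\phi|=3^{\pm3/2}$, then $|F|^2=13^{\pm1}$, whereas \eqref{star} requires $27^{\pm1}$.
\item If $\tan3\phi=-3^{-1/2}$ or $-3^{1/2}$, then ${\rm Re}\,F=-\frac12$ or $-\frac32$, whereas \eqref{star} requires ${\rm Re}\,F>0$.
\item If $\tan3\phi=3^{1/2}$, then $\sin\chi=0$, contrary to \eqref{alg}.
\end{itemize}
So $\tan3\phi=3^{-1/2}$ and $\sin^2\chi=\frac14$. The proposition follows from \eqref{alg}.
\end{proof}

\subsection{Proof of Theorem~\ref{H31}}
Every fibre is a plane quartic, on which the line $\omega=0$ cuts out $3S+S'$. For an irreducible fibre, this holds because $3S+S'$ is not a sum of two fibres of a map of degree two. A reducible fibre is the union of the cubic $x\mapsto(x^2-1,x^3-x)$ and the line through the three points $x_e$.

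By an affine change of coordinates such a quartic takes the form
\[
z^3+zy^3+t_1z^2y+t_3z^2+t_4zy+t_5y^2+t_6z+t_7y+t_9=0 .
\]
This form is unique up to $t_k\mapsto\lambda^kt_k$, which multiplies the standard differential by $\lambda^{-4}$. So if $G$ is a weighted homogeneous polynomial of weight $k$ in the $t_j$, then $G^4$ is a holomorphic section of $L_1^k$ over $\overline C$.

By Proposition~\ref{cusp}, all reducible cusps of all the Teichm\"uller curves in question give the same point of the weighted projective space. At this point $t_1$ is a non-zero multiple of $\sum x_e$. So there are universal constants $\gamma_k$ such that $G_k=t_k-\gamma_kt_1^k$ vanishes there. The $t_k$ are holomorphic in the plumbing parameters, and all four of these have order $m$. Hence $G_k$ vanishes to order at least $m$ at the cusp.

At a reducible cusp, let $Z$ be the component containing $S$. Then $Z^2=-3/m$. So $S-S'+\sum\frac m3Z$, summed over these cusps, has degree zero on all components of all fibres. Since $S-S'$ is torsion, this divisor has zero intersection with $S-S'$. By \eqref{selfint},
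\[
\sum\frac m3=\frac\ell4+\frac\ell2,\qquad\text{that is,}\qquad\sum m=\frac{9\ell}4 .
\]
Thus $G_k^4$ has at least $9\ell$ zeros, while its degree is $k\ell$. For $3\le k\le7$ it vanishes identically. These equations define, where $t_1\neq0$, one irreducible curve with parameter $t_9/t_1^9$. The Teichm\"uller curve must be dense in it, and so is unique. \qed

\begin{Remark}
An equation for the Kenyon--Smillie curve was found by Costantini and Kappes \cite{CK}.
\end{Remark}

\section{Cusps with two $4$-valent vertices}\label{fourvalent}

We use the standard first-order formula for plumbing. Suppose $\omega_\eta$ has the expansion $(a_0/\zeta_{\bar h}+a_1+\cdots)\,d\zeta_{\bar h}$ on the stable fibre. Since $\zeta_{\bar h}=q_e/\zeta_h$, plumbing the edge $e$ adds
\begin{equation}\label{first}
a_1q_e\,d\Big(\frac1{x-x_h}\Big)
\end{equation}
to $\omega_\eta$ on the component of $h$. The error is of second order in the plumbing parameters.

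\subsection{Two loops}

\begin{Lemma}\label{typef}
There is no cusp of type {\rm(f)}.
\end{Lemma}

\begin{proof}
Each component has an involution $\iota$ which exchanges the branches of its loop, exchanges the two joining nodes $e,e'$, and negates $\omega$. On the first component we change coordinates so that $\iota(x)=-x$. Let the loop be at $\pm a$, the nodes $e,e'$ at $\pm\xi$, and the zeros at $\pm s$. The value $s=\infty$ corresponds to a double zero.

If $s=\infty$, the ratio of the residues at $a$ and $\xi$ is $-\xi/a$. If $s$ is finite, put $x=is\tan(\varphi/2)$. By Theorem~\ref{rel}(i), the points $a$ and $\xi$ correspond to angles $\varphi=\alpha$ and $\varphi=\beta$ in $\pi\Q\setminus\pi\Z$. The ratio of the residues is then $-\sin\beta/\sin\alpha$. In both cases $\xi/a$ is real.

Let $\gamma\in H$ represent the first loop, and put $U=(x-a)/(x+a)$. Then $U(s)$ is a root of unity. Pairing Theorem~\ref{rel}(ii) with $\gamma$ gives
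\[
v(U(\xi))=m_e\la b\delta_e,\gamma\ra,\qquad v(U(-\xi))=-m_{e'}\la b\delta_e,\gamma\ra .
\]
As $U(-\xi)=1/U(\xi)$ and $|U(\xi)|\ne1$, we get $m_e=m_{e'}$.

Choose the plumbing coordinates at $e$ and $e'$ to correspond under $\iota$. Then $\iota$ extends to a hyperelliptic involution whenever $q_e=q_{e'}$. So $q_e\ne q_{e'}$ along our curve.

Let $\eta\in H$ represent the second loop. On the stable fibre, $\omega_\eta$ vanishes on the first component. On the second it is regular and non-zero at the joining nodes. Let $p$ be a path from $s$ through $e$ to a zero of the second component, and put
\[
\Psi=\int_p\omega_\eta+\int_{\iota p}\omega_\eta .
\]
This is a holomorphic function of the four plumbing parameters, and it vanishes when $q_e=q_{e'}$. Since $m_e=m_{e'}$, we have $n_p+n_{\iota p}=0$ in \eqref{period}. So $\Psi$ is constant along our curve, and hence zero. It follows that $\partial\Psi/\partial q_e=0$ at the origin.

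We compute this derivative by \eqref{first}. From the formula for $\omega$ we have $1/(x-\xi)=1/\zeta+c+O(\zeta)$ at the node $e$, where
\[
c=\frac{2\xi}{\xi^2-s^2}-\frac{2\xi}{\xi^2-a^2}-\frac1{2\xi}.
\]
Up to a non-zero factor, $p$ contributes $c-1/(s-\xi)$ and $\iota p$ contributes $1/(s+\xi)-1/(2\xi)$. Therefore
\[
\frac{4\xi}{\xi^2-s^2}-\frac{2\xi}{\xi^2-a^2}-\frac1\xi=0 .
\]
If $s=\infty$, this says that $a^2=3\xi^2$. If $s$ is finite, it says that $\xi$ is a critical point of $x(x^2-a^2)/(x^2-s^2)^2$. This function is a multiple of $\sin\varphi\,(\cos\varphi-\cos\alpha)$, so
\[
(2\cos\alpha)(2\cos\beta)=2\,(2\cos2\beta).
\]
For $\varphi\in\pi\Q\setminus\pi\Z$, a $2$-adic valuation of $2\cos\varphi$ is less than $\frac12$ unless $\varphi\in\frac\pi4\Z$, and it equals $\frac12$ at odd multiples of $\frac\pi4$. The last equation thus forces $\alpha,\beta\in\frac\pi4\Z$.

In both cases the ratio of the residues has degree at most two, whereas it is cubic.
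\end{proof}

\begin{Corollary}\label{H22}
The surface $(X,\omega)$ does not belong to $\HHH(2,2)^{\odd}$.
\end{Corollary}

\begin{proof}
Let $S$ be one of the zeros. By \eqref{selfint} and (C), the Wronskian of $\omega_2$ and $\omega_3$ at $S$ is a section of a line bundle of degree $(1-\lambda_2-\lambda_3)\ell>0$. So it vanishes on some fibre. There, two independent stable differentials vanish to order at least two at $S$.

This is impossible in type (e), where the stable differentials restrict to the component of $S$ injectively, with orders $0,1,2$ at $S$. Type (f) does not occur. So the fibre is irreducible, and by Riemann--Roch it has a function with a double pole at $S$ and no other pole. It is then hyperelliptic or a symmetric cusp, a contradiction.
\end{proof}

\subsection{Four joining nodes}

\begin{Lemma}\label{typee}
There is no cusp of type {\rm(e)} in $\HHH(1,1,1,1)$.
\end{Lemma}

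\begin{proof}
Use coordinates $x$ and $y$ on the two components, with the zeros at $0$ and $\infty$ and the nodes at $x_e$ and $y_e$. By Theorem~\ref{rel}(i), all ratios $x_e/x_f$ and $y_e/y_f$ are roots of unity.

On the second component, the functions $g=\omega_\eta/\omega$ span $\la1,y,y^{-1}\ra$. On the first, $\int_0^\infty\omega_\eta$ is constant in $t$. By \eqref{first}, $\sum c_er_e\,g'(y_e)/x_e=0$, where the sum is over the edges of minimal modulus. Put $\kappa_e=c_er_e/(x_ey_e)$ for these edges and $\kappa_e=0$ for the others. Using also the symmetric equation, we get
\[
\sum\kappa_ex_e^{\pm1}=\sum\kappa_ey_e^{\pm1}=0 .
\]
The vectors $(1),(x_e),(x_e^{-1})$ form a basis of the hyperplane $r^\perp\subset\C^4$, and the same holds for $y$.

Suppose $\sum\kappa_e\ne0$. Then $(y_e)$ and $(y_e^{-1})$ are combinations of $(x_e)$ and $(x_e^{-1})$. So the four $x_e$ satisfy an equation $(\alpha x^2+\beta)(\alpha'x^2+\beta')=x^2$. If this is an identity, then $y_e$ is proportional to $x_e^{\pm1}$, and the cusp is symmetric. If not, the $x_e$ form two opposite pairs, and two residues coincide by \eqref{residue}. Both are impossible.

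So $\sum\kappa_e=0$, and $\kappa$ is proportional to $r$. Hence all moduli are equal, and $c_e$ is proportional to $x_ey_e$. Thus $v(c_e)$ is independent of $e$. Summing Theorem~\ref{rel}(ii) over the four edges and using \eqref{residue} gives $\sum\rho_e\delta_e=0$. So $\rho_e$ is independent of $e$ for every $v$, and $r_e=\pm r_f$. This is again impossible.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
The non-hyperelliptic surfaces of genus three lie in five components of strata. Theorem~\ref{H4} excludes $\HHH(4)^{\odd}$, and Corollary~\ref{H22} excludes $\HHH(2,2)^{\odd}$.

In $\HHH(2,1,1)$, some cusp separates the two simple zeros, by Lemma~\ref{known}. It is of type (a), (b) or (d). In $\HHH(1,1,1,1)$, some cusp is reducible, and so appears in Proposition~\ref{list}. All these possibilities are excluded by Lemmas~\ref{typed}, \ref{typeb}, \ref{typec}, \ref{typea}, \ref{typef} and~\ref{typee}.

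So $(X,\omega)\in\HHH(3,1)$. The Kenyon--Smillie curve lies in this stratum and is algebraically primitive \cite{KS}. We conclude by Theorem~\ref{H31}. \qed

\subsection{Proof of Corollary~\ref{dense}}
By \cite{EMM}, the orbit closure is an affine invariant submanifold $M$. By \cite{Wr}, its field of definition is contained in the trace field $K$, and the degree of this field times the rank of $M$ is at most $3$.

Suppose the field is $K$. Then $M$ has rank one, and in a minimal stratum it is a closed orbit. This contradicts Theorem~\ref{H4}. So the field is $\Q$. The tangent space of $M$ then contains the tautological plane and its two Galois conjugates, which together span $H^1(X)$. Hence $M=\HHH(4)^{\odd}$. \qed

\begin{thebibliography}{BHM}

\bibitem[BHM]{BHM} M.~Bainbridge, P.~Habegger, M.~M\"oller, \emph{Teichm\"uller curves in genus three and just likely intersections in $\mathbf G_m^n\times\mathbf G_a^n$}, Publ. Math. IH\'ES 124 (2016), 1--98.

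\bibitem[BM]{BM} M.~Bainbridge, M.~M\"oller, \emph{The Deligne--Mumford compactification of the real multiplication locus and Teichm\"uller curves in genus 3}, Acta Math. 208 (2012), 1--92.

\bibitem[Ca]{Ca} K.~Calta, \emph{Veech surfaces and complete periodicity in genus two}, J. Amer. Math. Soc. 17 (2004), 871--908.

\bibitem[CM]{CM} D.~Chen, M.~M\"oller, \emph{Nonvarying sums of Lyapunov exponents of Abelian differentials in low genus}, Geom. Topol. 16 (2012).

\bibitem[CK]{CK} M.~Costantini, A.~Kappes, \emph{The equation of the Kenyon--Smillie $(2,3,4)$-Teichm\"uller curve}, J. Mod. Dyn. 11 (2017).

\bibitem[DRS]{DRS} H.~Darmon, V.~Rotger, I.~Sols, \emph{Iterated integrals, diagonal cycles and rational points on elliptic curves}, Publ. Math. Besan\c con (2012).

\bibitem[ELS]{ELS} J.~Ellenberg, A.~Logan, P.~Srinivasan, \emph{Certifying nontriviality of Ceresa classes of curves}, preprint (2024).

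\bibitem[EFW]{EFW} A.~Eskin, S.~Filip, A.~Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. 188 (2018).

\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani, A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the ${\rm SL}(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).

\bibitem[HLM]{HLM} P.~Hubert, E.~Lanneau, M.~M\"oller, \emph{Completely periodic directions and orbit closures of many pseudo-Anosov Teichm\"uller discs in $\mathcal Q(1,1,1,1)$}, arXiv:0707.0738.

\bibitem[KS]{KS} R.~Kenyon, J.~Smillie, \emph{Billiards on rational-angled triangles}, Comment. Math. Helv. 75 (2000).

\bibitem[Le1]{Le1} M.~Lee, \emph{Complete classification of algebraically primitive Teichm\"uller curves in $\Omega\mathcal M_g(g-1,g-1)^{\rm hyp}$}, arXiv:2609.24587.

\bibitem[Le2]{Le2} M.~Lee, \emph{Algebraically primitive Teichm\"uller curves in $\Omega\mathcal M_g(2g-2)^{\rm hyp}$}, arXiv:2609.26903.

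\bibitem[Ma]{Ma} H.~B.~Mann, \emph{On linear relations between roots of unity}, Mathematika 12 (1965).

\bibitem[MW]{MW} C.~Matheus, A.~Wright, \emph{Hodge--Teichm\"uller planes and finiteness results for Teichm\"uller curves}, Duke Math. J. 164 (2015).

\bibitem[Mc]{Mc} C.~McMullen, \emph{Teichm\"uller curves in genus two: torsion divisors and ratios of sines}, Invent. Math. 165 (2006).

\bibitem[Mo1]{Mo1} M.~M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Mo2]{Mo2} M.~M\"oller, \emph{Periodic points on Veech surfaces and the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math. 165 (2006).

\bibitem[Ve]{Ve} W.~Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. 97 (1989).

\bibitem[Wi]{Wi} K.~Winsor, \emph{Uniqueness of the Veech $14$-gon}, preprint (2022).

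\bibitem[Wr]{Wr} A.~Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. 18 (2014).

\bibitem[Zh]{Zh} I.~Zharkov, \emph{$C$ is not equivalent to $C^-$ in its Jacobian: a tropical point of view}, Int. Math. Res. Not. (2015).

\end{thebibliography}

\end{document}
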